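\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\usepackage{hyperref}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\bsn}{\par\bigskip\noindent}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\skn}{\par\smallskip\noindent}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\A}{{\mathscr A}}
\newcommand{\D}{{\mathscr D}}
\newcommand{\OO}{{\mathscr O}}
\newcommand{\M}{{\mathscr M}}
\newcommand{\Nc}{{\mathscr N}}
\newcommand{\Qc}{{\mathscr Q}}
\newcommand{\Xc}{{\mathscr X}}
\newcommand{\Zc}{{\mathscr Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ab}{{\mathbb A}}
\newcommand{\af}{{\mathfrak a}}
\newcommand{\mf}{{\mathfrak m}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\DR}{{\rm DR}}
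\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\vol}{{\rm vol}}
\newcommand{\nv}{\widehat{\rm vol}}
\newcommand{\al}{\alpha}
\newcommand{\alt}{\widetilde{\alpha}}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\dd}{\partial}
\newcommand{\ddd}{{\rm d}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\hbox{}\bs
\centerline{\large Minimal Exponents and Local Volumes in Higher Codimension}
\bs\bs
\vbox{\noindent\narrower\smaller
{\bf Abstract.} We show that the minimal exponent of a complete intersection with rational singularities controls the lifting of its Koll\'ar components to the ambient variety. If the dimension is $n$, the codimension is $r$, and the minimal exponent is at least $r+\ga$ with $0<\ga\les1$, we deduce that the local volume is at least $\ga^n\bigl((n+r)/(r+\ga)\bigr)^{n+r}$. This is sharp, and nothing is assumed about $r$ or the singular locus. A weighted version on singular ambient varieties shows that a $1$-Du Bois Fano complete intersection in a K-semistable Fano manifold is K-semistable if its index does not exceed any of its degrees. The proof compares a degeneration with the Verdier specialization, using the strictness of bifiltered direct images of Hodge modules.}
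\bs\bs
\centerline{\bf Introduction}
\bsn
For a local complete intersection $Z$ of codimension $r$ in a smooth complex variety $X$, the minimal exponent $\alt(Z)$ is defined in \cite{CDMO} by means of the $V$-filtration along $Z$. One has $\alt(Z)>r$ if and only if $Z$ has rational singularities, and $\alt(Z)\ges r+1$ if and only if $Z$ is $1$-Du Bois. The latter criterion rests on the description of the restrictions of Hodge modules by the $V$-filtration, see \cite{CD}, \cite{CDS}. As long as $\alt(Z)\les r$, the minimal exponent is the log canonical threshold, and is computed by valuations. Above $r$ its relation to valuations is much less clear, even for hypersurfaces, see the introduction of \cite{CM}. In this paper we show that, between $r$ and $r+1$, it governs the {\it extension of valuations from $Z$ to $X$.}
\sk
It is useful to allow weights and a singular ambient variety. Let $X$ be a complex variety with rational Gorenstein singularities, and $Z\subset X$ a subvariety of dimension $n\ges1$ with rational singularities, whose ideal is generated by a regular sequence $f_1,\dots,f_r$. We work near a point $x\in Z$. So we may assume that $X$ is closed in a smooth affine variety $S$, that the $f_j$ are defined on $S$, and that $\om_X$, $\om_S$ are trivial. Let $M$ be the left $\D_S$-module underlying the intersection complex Hodge module of $X$. The first nonzero piece of its Hodge filtration is $\om_X\otimes\om_S^{-1}$, see for instance \cite{KS}. Let $e$ be a generator of this sheaf. The direct image of $M$ by the graph embedding of $(f_1,\dots,f_r)$ is
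$$B={\textstyle\bigoplus}_{\be\in\N^r}\,M\dd_t^{\be}\de,$$
where $t_1,\dots,t_r$ are the coordinates of $\Ab^r$. For positive integers $d=(d_1,\dots,d_r)$ with sum $|d|$, let $V_d$ be the $V$-filtration on $B$ for which $t_j$ has weight $d_j$, see 1.1 below. We consider the following condition on a rational number $\ga$:
$$0<\ga\les d_j\quad\hbox{and}\quad e\,\dd_{t_j}\de\in V_d^{|d|+\ga-d_j}B\quad\hbox{for all}\,\,\,j\in[1,r].\leqno(1)$$
If $X$ is smooth and $d=(1,\dots,1)$, this says that $0<\ga\les1$ and $\alt_x(Z)\ges r+\ga$. (For $X$ singular and $r=1$, minimal exponents are studied in \cite{DP}.)
\sk
A divisorial valuation $u$ of $Z$ centered at $x$, with values in $\Q$, will be called {\it special\/} if $\Gr_u\OO_{Z,x}$ is a finitely generated $\C$-algebra with rational singularities. Every Koll\'ar component defines such a valuation. We denote by $A_Z(u)$ and $\vol(u)$ its log discrepancy and its volume, and use the same terms on $X$.
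\msn
{\bf Theorem 1.} {\it Assume $(1)$. Let $u$ be a special valuation of $Z$ centered at $x$, and $m$ a rational number with $m\ges A_Z(u)/\ga$. Then there is a special valuation $v$ of $X$ centered at $x$ with the following properties: $v(f_j)=d_jm$, the initial forms $\bar f_j$ are a regular sequence in $\Gr_v\OO_{X,x}$, the filtration of $u$ is the quotient of that of $v$, and
$$\Gr_v\OO_{X,x}/(\bar f_1,\dots,\bar f_r)=\Gr_u\OO_{Z,x}.\leqno(2)$$
Moreover we have}
$$A_X(v)=A_Z(u)+|d|m,\qquad\vol(v)=\frac{\vol(u)}{d_1\cdots d_r\,m^r}.\leqno(3)$$
\ms
Such a lifting exists for $m\gg0$ by an elementary argument. The point is the bound $A_Z(u)/\ga$, which does not depend on the generators and relations of $\Gr_u\OO_{Z,x}$. Because of this uniformity, it can be applied to the {\it local volume\/} of Li \cite{Li},
$$\nv(Z,x):=\inf\nolimits_u A_Z(u)^n\,\vol(u),$$
where $u$ runs over the valuations centered at $x$.
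\msn
{\bf Theorem 2.} {\it If $(1)$ holds, then
$$\nv(Z,x)\ges\frac{d_1\cdots d_r\,\ga^n}{(|d|+\ga)^{n+r}}\,\nv(X,x).\leqno(4)$$
In particular, for any $n$-dimensional complete intersection $Z$ with rational singularities and of codimension $r$ in a smooth variety, we have}
$$\nv(Z,x)\ges\ga^n\Bigl(\frac{n+r}{r+\ga}\Bigr)^{n+r}\quad\hbox{\it with}\quad\ga:=\min\{\alt_x(Z)-r,\,1\}.\leqno(5)$$
\ms
Equality in (5) occurs in every codimension, see Example~2.4a. Applying (4) to cones, we get a criterion for the K-semistability of singular Fano varieties in which only their local singularities appear.
\msn
{\bf Theorem 3.} {\it Let $P$ be a K-semistable Fano manifold with $-K_P\sim iH$ for an ample divisor $H$. Let $Y\subset P$ be a complete intersection of positive dimension of members of $|d_1H|,\dots,|d_rH|$ with $0<i-|d|\les\min_jd_j$. Assume one of the following conditions:
\skn
{\rm(a)} the $d_j$ are all equal, and $\alt(Y)\ges i/d_1$,
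\skn
{\rm(b)} $Y$ is $1$-Du Bois, that is, $\alt(Y)\ges r+1$.
\skn
Then $Y$ is K-semistable.}
\ms
The bound in (a) is the one under which Park \cite{Pa} proved the GIT semistability of projective hypersurfaces. It cannot be lowered, see Example~2.4b. The K-stability of Fano complete intersections is a well-known problem already in the smooth case, see \cite{XZ}, \cite{CDG}. In projective space it was proved for smooth hypersurfaces of degree at least $3$ and index $1$ or $2$ in \cite{Fu}, \cite{AZ}, for smooth complete intersections of index $1$ and dimension at least $10r$ in \cite{Zh}, and for general complete intersections other than linear spaces and quadrics in \cite{CDG}. Some singular complete intersections of index $1$ and large dimension are treated in \cite{LZ}. Theorem~3 gives only semistability, but it requires no generality and no bound on the dimension, the codimension or the singular locus.
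\sk
For the proof of Theorem~1 we decrease $m$ as far as possible. At the smallest value, $\Gr_v\OO_{X,x}$ is a nontrivial deformation of $\Gr_u\OO_{Z,x}$ of negative weight. Such a step is familiar from the construction of bubbles in \cite{Su}, \cite{Od}. We then map the degeneration defined by $v$ to the deformation space of the Verdier specialization, where the Hodge and $V$-filtrations are described as in \cite[1.2]{CDS}. The direct image theorem for Hodge modules transports (1) to the degeneration, much as it is used on log resolutions in \cite{CM}. If $m>A_Z(u)/\ga$, this produces vector fields trivializing the deformation, which is a contradiction.
\sk
The method sees only the first two steps of the Hodge filtration. This limitation is real: Theorem~1 becomes false if $\ga$ is replaced by $\alt_x(Z)-r$ without truncation, see Example~2.4c. We do not know whether (5) holds in every codimension after this replacement, and we do not prove a converse to Theorem~1.
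\sk
Section 1 collects the facts we need on $V$-filtrations and special valuations, and contains the Hodge-theoretic step. Section 2 contains the proofs of the three theorems, followed by examples.
\bs\bs
\vbox{\centerline{\bf 1. $V$-filtration and degenerations}
\bsn
In this section we recall some known results, and deduce from (1) an extension property on degenerations of $X$.}
\bsn
{\bf 1.1.~Weighted $V$-filtration.} Let $V_d^i\D$ be the sum of the $\D_S\,t^a\dd_t^b$ with $d\cdot(a-b)\ges i$, and set $\te:=\sum_jd_jt_j\dd_{t_j}$. A $\D$-module $B$ underlying a mixed Hodge module on $S\times\Ab^r$ has a unique good decreasing filtration $V_d$, indexed discretely and left-continuously by $\Q$, such that $\te-\al+|d|$ is nilpotent on $\Gr_{V_d}^{\al}B$, see \cite{BMS}, \cite{CDO}. A section $\mu$ belongs to $V_d^{\al}B$ if and only if
$$b(\te)\mu\in V_d^1\D\cdot\mu\leqno(1.1.1)$$
for a nonzero polynomial $b$ whose roots are rational and at least $\al-|d|$. We write $V$ instead of $V_d$ if $d=(1,\dots,1)$. If all the $d_j$ are equal, then $V_d^{d_1\al}=V^{\al}$. The filtration is compatible with smooth pullbacks and closed embeddings in the variables of $S$, and with the multiplication of the $t_j$ by invertible functions on $S$.
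\sk
We need two properties of the case $r=1$. Let $W$ be the product of a smooth variety with the affine line with coordinate $s$, and $\iota:W^*\to W$ the inclusion of $\{s\ne0\}$. If $(\M,F)$ underlies a mixed Hodge module on $W$, and $V$ is taken along $\{s=0\}$, then
$$F_pV^1\M=V^1\M\cap\iota_*\iota^*F_p\M,\leqno(1.1.2)$$
see \cite[Prop.\,3.2.2]{mhp}. Let now $(\Nc,F)$ underlie a mixed Hodge module on $W\times\PP^k$, and let $\pi$ be the projection to $W$. Then the direct image of the relative de Rham complex $\DR_{\pi}\Nc$ is bistrict for $F,V$, and induces the Hodge and $V$-filtrations on its cohomology, see \cite[Prop.\,3.3.17]{mhp}, \cite[2.14]{mhm}. In particular, if $\M$ is the $0$-th direct image, then
$$R^0\pi_*(F_pV^1\DR_{\pi}\Nc)=F_pV^1\M.\leqno(1.1.3)$$
The Hodge filtrations of $M$, $B$ and of the modules constructed from them will be shifted so that their first nonzero piece (on $\{s\ne0\}$ if $s$ is present) is $F_0$.
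\msn
{\bf 1.2.~Special valuations.} For a divisorial valuation $u$ of $Z$ centered at $x$, let $\af_{\la}(u)$ be the ideal of the functions of value at least $\la$. By definition
$$\vol(u)=\lim_{\la\to\infty}n!\,\la^{-n}\dim\OO_{Z,x}/\af_{\la}(u).$$
These ideals define the $\mf_x$-adic topology by Izumi's theorem \cite{Re}. We use the following facts on klt singularities, see \cite{LX}, and also \cite{dFEM}, \cite{Li} for (ii).
\msn
(i) The local volume is the infimum of $A_Z(u)^n\vol(u)$ over the valuations defined by Koll\'ar components. The graded ring of such a valuation is that of a klt cone. Hence the valuation is special.
\skn
(ii) The local volume of a smooth point of dimension $N$ is $N^N$.
\skn
(iii) Let $Y$ be a klt Fano variety of dimension $N-1$ with $-K_Y\sim iH$ for an ample Cartier divisor $H$. Then the local volume of the vertex of the cone over $(Y,H)$ is at most $i^NH^{N-1}$, and equality holds if and only if $Y$ is K-semistable.
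\ms
Assume $u$ is special and $\Z$-valued. Let $g_1,\dots,g_k$ be functions whose initial forms generate $G:=\Gr_u\OO_{Z,x}$, and put $w_i:=u(g_i)>0$. Successive approximation in the completion shows that $\af_{\la}(u)$ is generated near $x$ by the monomials $g^{\nu}$ with $w\cdot\nu\ges\la$. Shrinking $Z$, we get the variety
$$\Zc:=\Spec{\textstyle\bigoplus}_{\la\in\Z}\,\af_{\la}(u)s^{-\la}=\Spec\OO(Z)[s,g_1/s^{w_1},\dots,g_k/s^{w_k}].$$
Its ring is graded with $\deg s=-1$. The fiber $Z_0$ over $s=0$ is $\Spec G$, and its complement is $Z\times\C^*$. If $\om'$ generates $\om_Z$, then
$$\hbox{$s^{-A_Z(u)}\om'\wedge\ddd s$ has neither zeros nor poles on the smooth part of $\Zc$.}\leqno(1.2.1)$$
Indeed, it is enough to verify this at the generic point of $Z_0$. Write $u=c\,{\rm ord}_E$, and take local coordinates $y,x'$ at a general point of $E=\{y=0\}$. The order of $\sum_ih_is^i$ along $Z_0$ is $\min_i(u(h_i)+i)$. So $y/s^c,x',s$ are local coordinates at a general point of $Z_0$. The assertion follows, since $\om'$ is $y^{A_Z(E)-1}\ddd y\wedge\ddd x'$ up to a unit. All this applies equally to special valuations of $X$.
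\msn
{\bf Lemma~1.2.} {\it The ring $G$ has no nonzero homogeneous derivation of degree less than $-A_Z(u)$.}
\msn
{\it Proof.} Dividing the form in (1.2.1) by $\ddd s$, we get a nowhere vanishing $n$-form of degree $A_Z(u)$ on the smooth part $Z_0^{\circ}$ of $Z_0$. Its contraction with a derivation as in the statement is a homogeneous form $\eta$ of degree $a<0$ on $Z_0^{\circ}$. Since $Z_0$ has rational singularities, $\eta$ extends to a resolution of $Z_0$, see \cite[Cor.\,1.8]{KS}. The $\C^*$-action extends to a morphism $\Ab^1\times Z_0^{\circ}\to Z_0$. By properness this lifts to the resolution near the generic point of $\{0\}\times Z_0^{\circ}$. So the pullback of $\eta$ is regular there. Its restriction to $\{\la\}\times Z_0^{\circ}$ is $\la^a\eta$, hence $\eta=0$. Lemma~1.2 follows.
\msn
{\bf 1.3.~Comparison with the Verdier specialization.} Let $m,w_1,\dots,w_k$ be positive integers, and $g_1,\dots,g_k$ functions on $S$. Set
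$$z_j:=f_j/s^{d_jm},\quad y_i:=g_i/s^{w_i},\quad\A:=\OO(X)[s,z,y]\subset\OO(X)[s,s^{-1}].\leqno(1.3.1)$$
Put $W:=S\times\Ab^r\times\Ab^1$, with coordinates $z,s$ on the last two factors. Then $\Xc:=\Spec\A$ is a closed subvariety of $W\times\Ab^k$. Let $U\subset\Xc$ be the open subset on which $s:\Xc\to\Ab^1$ is smooth, and $D:=U\cap\{s=0\}$. The projection $\phi:U\to W$ is an immersion on $U^*:=U\setminus D=X_{\rm reg}\times\C^*$. So we have a short exact sequence of sheaves
$$0\to T_U\buildrel{\ddd\phi}\over\longrightarrow\phi^*T_W\to\Qc\to0.\leqno(1.3.2)$$
The sheaf $\Qc$ has torsion along $D$ in general, and this will be essential. Let $\om$ be the generator of $\om_X$ corresponding to $e$.
\msn
{\bf Proposition~1.3.} {\it Assume $(1)$. For $j\in[1,r]$ and an integer $c\les(|d|+\ga)m$, the section
$$s^{-c}(\om\wedge\ddd s)\otimes[\dd_{z_j}]$$
of $\om_U\otimes\Qc$ over $U^*$ is the restriction of a section over $U$.}
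\msn
{\it Proof.} Let $q:W^*\to S\times\Ab^r$ be the smooth morphism given by $t_j=s^{d_jm}z_j$. Set $\M:=\iota_*q^*B$. This underlies a mixed Hodge module, whose nearby cycles along $s$ are a weighted Verdier specialization of $B$. Its restriction to $W^*$ is the direct image of $M[s,s^{-1}]$ by the graph embedding of the $f_j/s^{d_jm}$, with delta function $\de'=s^{|d|m}q^*\de$. Consider
$$\mu:=s^{-c}e\,\dd_{z_j}\de'=s^lq^*(e\,\dd_{t_j}\de)\quad\hbox{with}\quad l:=(|d|+d_j)m-c.$$
For any section $\nu$ of $B$ we have
$$s\dd_s(q^*\nu)=m\,q^*(\te\nu),\qquad q^*(t^a\dd_t^b\nu)=s^{m\,d\cdot(a-b)}z^a\dd_z^b\,q^*\nu.$$
By (1) and (1.1.1), there is thus a polynomial $b$ with rational roots at least $\ga-d_j$ such that
$$b\bigl((s\dd_s-l)/m\bigr)\mu\in V^1\D_W\cdot\mu.$$
As a polynomial in $s\dd_s$, the operator on the left has its roots at least
$$m(\ga-d_j)+l=(|d|+\ga)m-c\ges0.$$
So $\mu\in V^1\M$ by (1.1.1) for the hypersurface $\{s=0\}$. Since $e\,\dd_{t_j}\de\in F_1B$, it follows from (1.1.2) that
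$$\mu\in F_1V^1\M.\leqno(1.3.3)$$
\sk
Take the direct image of $q^*B$ by the closed embedding $W^*\to W^*\times\PP^k$ defined by the $g_i/s^{w_i}$. Let $\Nc$ be its open direct image on $W\times\PP^k$. The direct image of $\Nc$ by $\pi$ is $\M$, as a mixed Hodge module. Since $W$ is affine, (1.1.3) shows that $\mu$ comes from a class in the $0$-th hypercohomology over $W\times\PP^k$ of
$$F_1V^1\DR_{\pi}\Nc=\bigl[\,\Om^{k-1}_{\PP^k}\otimes F_0V^1\Nc\to\Om^k_{\PP^k}\otimes F_1V^1\Nc\,\bigr],$$
where the terms are placed in degrees $-1,0$. We take the image of this class in the hypercohomology of $\Gr^F_1V^1\DR_{\pi}\Nc$, and restrict it to the open subset
$$W':=(W\times\Ab^k)\setminus(\Xc\setminus U).$$
\sk
The subvariety $U\subset W'$ is closed, smooth, and transversal to $\{s=0\}$, and $\Nc|_{W'}$ is the $\D$-module direct image of $\OO_U(*D)$. By transversality, $V^1\Nc|_{W'}$ is the $\D$-module direct image of $\OO_U$. Its Hodge filtration is the usual one by (1.1.2). Denoting by $N$ the normal bundle of $U\subset W'$, we thus have on $W'$
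$$\Gr^F_0V^1\Nc=\det N,\qquad\Gr^F_1V^1\Nc=\det N\otimes N.$$
The canonical sheaves of $W$ and $\Ab^k$ are trivialized, so that $\det N=\om_U$. Hence the restriction of $\Gr^F_1V^1\DR_{\pi}\Nc$ to $W'$ is
$$\om_U\otimes\bigl[\,\OO_U^{\,k}\to N\,\bigr],$$
where the differential sends the standard basis to the classes of the $\dd_{y_i}$, up to sign. This differential is injective, since it is so on $U^*$, and its cokernel is $\Qc$. Our class therefore gives a section of $\om_U\otimes\Qc$ over $U$.
\sk
Over $U^*$ the sheaf $\Qc$ is the normal bundle of $U^*$ in $W$, and the construction is just the natural map $F_1\M\to\Gr^F_1\M=\om_U\otimes\Qc$. It sends $\mu$ to the section in the statement, up to sign. This proves Proposition~1.3.
\bs\bs
\vbox{\centerline{\bf 2. Proofs of the main theorems}
\bsn
In this section we construct the lifted valuations, derive the statements on volumes and K-semistability, and discuss their sharpness.}
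\bsn
{\bf 2.1.~Proof of Theorem~1.} Put $G:=\Gr_u\OO_{Z,x}$. Choose $g=(g_1,\dots,g_k)$ in $\OO_{X,x}$ such that the initial forms of the $g_i|_Z$ generate $G$, and have degrees $w_i>0$. Fix a subset $\Lambda\subset\N^k$ such that the corresponding monomials in these generators form a basis of $G$. Fix also weighted homogeneous polynomials $q_1,\dots,q_l$ of degrees $e_1,\dots,e_l$ generating their ideal of relations. These data will not change, but we shall modify the $g_i$ by elements of $I:=(f_1,\dots,f_r)$.
\sk
Every element of $\widehat{\OO}_{Z,x}$ is uniquely a series in the $g^{\nu}$ with $\nu\in\Lambda$. Its value under $u$ is the least weight $w\cdot\nu$ which occurs. Since the $f_j$ form a regular sequence, every $h\in\widehat{\OO}_{X,x}$ then has a unique expansion
$$h={\textstyle\sum}_{\nu\in\Lambda,\,\ka\in\N^r}\,c_{\nu,\ka}\,g^{\nu}f^{\ka}\qquad(c_{\nu,\ka}\in\C).\leqno(2.1.1)$$
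For a rational number $m>0$, we call $w\cdot\nu+m\,d\cdot\ka$ the weight of the monomial $g^{\nu}f^{\ka}$. Let $v_{g,m}(h)$ be the least weight occurring in (2.1.1).
\sk
In the expansion of $q_a(g)$, the terms with $\ka=0$ have weights greater than $e_a$. Let $m(g)$ be the supremum of $0$ and of the numbers
$$(e_a-w\cdot\nu)/(d\cdot\ka),\leqno(2.1.2)$$
where $a\in[1,l]$, $\ka\ne0$, and $g^{\nu}f^{\ka}$ occurs in the expansion of $q_a(g)$. For any $\varepsilon>0$, the numbers of the form (2.1.2) which exceed $\varepsilon$ belong to a finite set independent of $g$. In particular the supremum is attained. By Lemma~2.1 below, $v_{g,m}$ has all the required properties if $m\ges m(g)$. So it is enough to find $g$ with $m(g)\les A_Z(u)/\ga$. By the finiteness just noted, it suffices to show that $m(g)$ can be decreased whenever $m(g)>A_Z(u)/\ga$.
\sk
Assume this inequality, and set $m:=m(g)$, $v:=v_{g,m}$, $R:=\Gr_v\OO_{X,x}$. Proposition~2.1 below gives commuting homogeneous derivations $\xi_1,\dots,\xi_r$ of $R$ with $\xi_j(\bar f_i)=\de_{i,j}$. They have negative degrees, hence are locally nilpotent. The Taylor formula
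$$\tau(h):={\textstyle\sum}_{\ka\in\N^r}\,(-\bar f\,)^{\ka}\,\xi^{\ka}(h)/\ka!$$
defines an endomorphism of the graded algebra $R$. It kills the $\bar f_j$, and is the identity modulo the ideal they generate. As $q_a(\bar g)$ belongs to this ideal, we get
$$q_a(\tau(\bar g))=\tau(q_a(\bar g))=0.\leqno(2.1.3)$$
\sk
Choose $g'_i\in g_i+I$ with $v(g'_i)=w_i$ and with initial form $\tau(\bar g_i)$. Since $R$ is free over $\C[\bar f\,]$, the elements $\tau(\bar g)^{\nu}\bar f^{\ka}$ with $\nu\in\Lambda$ form a basis of $R$. This implies that $v_{g',m}=v$. By (2.1.3) we have $v(q_a(g'))>e_a$ for all $a$. So all the numbers (2.1.2) associated with $g'$ are less than $m$, that is, $m(g')<m(g)$. Theorem~1 is thus reduced to the following two assertions.
\msn
{\bf Lemma~2.1.} {\it If $m\ges m(g)$ and $m>0$, then $v:=v_{g,m}$ is a special valuation of $X$ with all the properties in Theorem~$1$. The ideal $\af_{\la}(v)$ is generated near $x$ by the monomials in $g,f$ of weight at least $\la$, and $R:=\Gr_v\OO_{X,x}$ is free over $\C[\bar f\,]$.}
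\msn
{\it Proof.} Take any monomial $g^{\nu}f^{\ka}$ with $\nu\in\N^k$, of weight $\la$. We can write $g^{\nu}$ as a linear combination of monomials of the same weight with exponents in $\Lambda$, plus a weighted homogeneous combination of the $q_a(g)$. Substitute the expansions of the $q_a(g)$. Since $m\ges m(g)$, the monomials which result from this substitution have either a larger weight, or the same weight and a larger $d\cdot\ka$. There are only finitely many monomials of bounded weight. So the iteration of this procedure converges to the expansion of $g^{\nu}f^{\ka}$, and shows that $v(g^{\nu}f^{\ka})\ges\la$.
\sk
It follows that $\{v\ges\la\}$ is the ideal generated by the monomials of weight at least $\la$. These ideals are $\mf_x$-primary for $\la>0$, and form a multiplicative filtration with quotient $\af_{\la}(u)$ on $Z$. The graded ring $R$ is generated by the $\bar g_i,\bar f_j$, and has the basis $\bar g^{\nu}\bar f^{\ka}$ with $\nu\in\Lambda$. We get the freeness and (2). By Elkik's theorem \cite{El}, $\Spec R$ has rational singularities at its vertex, and hence everywhere because of the grading. Being normal and connected, it is integral. So $v$ is a valuation. It is divisorial, since its value group is cyclic and $\dim R=\dim X$. The Hilbert series of $R$ is that of $G$ divided by $\prod_j(1-T^{d_jm})$, which gives the second equality in (3).
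\sk
For the first equality we may assume that $m$ and the $w_i$ are integers, multiplying $u,v,m$ by a common factor. We shrink $S$ so that the $g_i$ are defined on $S$, and $x$ is the only common zero of the $g_i,f_j$ on $X$. Then the ring $\A$ in (1.3.1) is $\bigoplus_{\la}\af_{\la}(v)s^{-\la}$. The expansions show that
$$\af_{\la}(v)\cap I={\textstyle\sum}_jf_j\,\af_{\la-d_jm}(v).$$
So the subscheme $\{z=0\}\subset\Xc$ is the variety $\Zc$ of 1.2. At the generic point of $Z_0$, the regular sequence $s,z_1,\dots,z_r$ generates the maximal ideal of the local ring of $\Xc$, which is therefore regular. By (1.2.1) for $v$, the form $s^{-A_X(v)}\om\wedge\ddd s$ generates $\om_{\Xc}$ there. Dividing it by $\ddd z_1\wedge\cdots\wedge\ddd z_r$, we get the generator
$$s^{|d|m-A_X(v)}\om'\wedge\ddd s\quad\hbox{with}\quad\om':=\om/(\ddd f_1\wedge\cdots\wedge\ddd f_r)$$
of $\om_{\Zc}$, up to sign. Comparison with (1.2.1) for $u$ gives $A_X(v)=A_Z(u)+|d|m$. This proves Lemma~2.1.
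\msn
{\bf Proposition~2.1.} {\it In the notation of Lemma~$2.1$, assume $(1)$ and $m>A_Z(u)/\ga$. Then $R$ has commuting homogeneous derivations $\xi_1,\dots,\xi_r$ with $\xi_j(\bar f_i)=\de_{i,j}$.}
\msn
{\it Proof.} After scaling we may assume that $m$, $\ga m$ and the $w_i$ are integers. Since $\ga\les d_j$, we have
$$d_jm\ges\ga m>A_Z(u).\leqno(2.1.4)$$
We first show:
$$\hbox{a $\C[\bar f\,]$-linear derivation of $R$ of degree less than $-A_Z(u)$ vanishes.}\leqno(2.1.5)$$
Otherwise, let $p\ges0$ be the largest integer such that its image is contained in $(\bar f\,)^p$. It induces a nonzero derivation from $G$ to
$$(\bar f\,)^p/(\bar f\,)^{p+1}={\textstyle\bigoplus}_{|\ka|=p}\,G\bar f^{\ka}.$$
The components are derivations of $G$ of degrees less than $-A_Z(u)$. This contradicts Lemma~1.2.
\sk
We use the notation of 1.3. As in the proof of Lemma~2.1, we have $\A/s\A=R$, and $z_i$ induces $\bar f_i$. The divisor $D$ is the smooth part of $\Spec R$, so $\Gamma(D,\OO_D)=R$ by normality. By (1.2.1), the sheaf $\om_U$ is trivialized by $s^{-A_X(v)}\om\wedge\ddd s$. By (3) and (2.1.4), the integer $c:=A_X(v)+1$ is at most $(|d|+\ga)m$. Fix $j$. Proposition~1.3 then gives $\sigma\in\Gamma(U,\Qc)$ such that
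$$s\sigma=[\dd_{z_j}]\quad\hbox{on}\,\,\,U^*.$$
\sk
Cover $U$ by affine open subsets $U_a$, and lift $\sigma$ to $\sigma_a\in\Gamma(U_a,\phi^*T_W)$. By (1.3.2) there are unique vector fields $\eta_a$ on $U_a\setminus D$ and $\zeta_{a,b}$ on $U_a\cap U_b$ such that
$$\ddd\phi(\eta_a)=\dd_{z_j}-s\sigma_a,\qquad\ddd\phi(\zeta_{a,b})=\sigma_b-\sigma_a.$$
The injectivity of $\ddd\phi$ implies that $\eta_a-\eta_b=s\zeta_{a,b}$. So the $\eta_a$ glue to a derivation
$$\eta:\A\to\Gamma\bigl(U,\OO_U(*D)/s\OO_U\bigr)\quad\hbox{with}\quad\eta(z_i)=\de_{i,j},\quad\eta(s)=0.\leqno(2.1.6)$$
The target is a graded $\A$-module, since $U$ is stable under the $\C^*$-action. The homogeneous component of $\eta$ of degree $-d_jm$ again satisfies (2.1.6), and we replace $\eta$ by it.
\sk
As $\A$ is finitely generated, there is a least integer $p\ges0$ such that $\eta$ takes its values in $\Gamma(U,s^{-p}\OO_U/s\OO_U)$. The coefficient of $s^{-p}$ is a derivation from $\A$ to $\Gamma(D,\OO_D)=R$ killing $s$. It thus defines a derivation $\xi_j$ of $R$, of degree $-d_jm-p$. If $p>0$, then $\xi_j$ is nonzero by the minimality of $p$, and kills all the $\bar f_i$ by (2.1.6). This is impossible by (2.1.4) and (2.1.5). Hence $p=0$ and $\xi_j(\bar f_i)=\de_{i,j}$.
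\sk
Finally, $[\xi_i,\xi_j]$ is $\C[\bar f\,]$-linear of degree $-(d_i+d_j)m$, and vanishes by (2.1.5). This completes the proofs of Proposition~2.1 and Theorem~1.
\msn
{\bf 2.2.~Proof of Theorem~2.} Let $u$ be a special valuation of $Z$ centered at $x$. Take $v$ as in Theorem~1 with $m=A_Z(u)/\ga$. By (3) we have
$$\nv(X,x)\les A_X(v)^{n+r}\vol(v)=\frac{(|d|+\ga)^{n+r}}{d_1\cdots d_r\,\ga^n}\,A_Z(u)^n\,\vol(u).$$
So (4) follows from (i) in 1.2. If $X$ is smooth and $Z$ has rational singularities, then $\alt_x(Z)>r$ by \cite{CDMO}, and (1) holds for $d=(1,\dots,1)$ with $\ga$ as in (5). We then get (5) from (ii) in 1.2. This proves Theorem~2.
\msn
{\bf 2.3.~Proof of Theorem~3.} Put $\ga:=i-|d|$. In both cases $\alt(Y)>r$. So $Y$ is a Fano variety with rational Gorenstein singularities, and $-K_Y\sim\ga H|_Y$. Let $X$ be the cone over $(P,H)$ with vertex $x$, and $f_1,\dots,f_r$ the homogeneous equations of $Y$. The variety $X$ has rational Gorenstein singularities, and $\om_X$ has a generator $\om$ of degree $i$. The subscheme $Z:=\{f=0\}$ is Cohen--Macaulay of dimension $n\ges2$, and normal outside $x$. Hence it is the normal cone over $(Y,H|_Y)$, and has rational singularities.
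\sk
We show that (1) holds. Locally on $P$, the variety $X\setminus\{x\}$ is the product of $P$ with $\C^*$, and the $f_j$ are local equations of $Y$ up to units. So (1) can be verified outside $x$ on the pair $Y\subset P$. In case (a) it is equivalent to $\alt(Y)\ges r+\ga/d_1=i/d_1$, since $V_d^{d_1\al}=V^{\al}$. In case (b) it follows from Lemma~2.3 below, since $\ga\les d_j$.
\sk
To treat the vertex, embed $X$ in an affine space $S$ by homogeneous coordinates $x_l$ of positive degrees $a_l$, and choose homogeneous extensions of the $f_j$. Put $E:=\sum_la_l\dd_{x_l}x_l$. Since $\om$ has degree $i$, we have $Ee=ie$. (This holds outside $x$, and $M$ has no nonzero section supported at $x$.) Using the Euler relations for the $f_j$, we get for $\mu:=e\,\dd_{t_j}\de$
$$E\mu=\bigl(i-d_j-(\te+|d|)\bigr)\mu.\leqno(2.3.1)$$
Suppose $\mu\notin V_d^{i-d_j}B$. Then $\mu$ defines a nonzero section of $\Gr_{V_d}^{\al}B$ for some $\al<i-d_j$. By the preceding paragraph this section is supported at $x$. By Kashiwara's equivalence, $E$ acts semisimply with nonpositive eigenvalues on any $\D_S$-module supported at $x$. On the other hand, (2.3.1) shows that our section is a generalized eigenvector with eigenvalue $i-d_j-\al>0$. This contradiction proves (1), since $i=|d|+\ga$.
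\sk
As $P$ is K-semistable, (iii) in 1.2 gives $\nv(X,x)=i^{n+r}H^{n+r-1}$. So (4) becomes
$$\nv(Z,x)\ges\ga^n\,d_1\cdots d_r\,H^{n+r-1}=\ga^n(H|_Y)^{n-1}.$$
By (iii) again, $Y$ is K-semistable. This proves Theorem~3.
\msn
{\bf Lemma~2.3.} {\it Let $Y$ be defined by a regular sequence $f_1,\dots,f_r$ in a smooth variety $P$, with $\alt(Y)\ges r+1$. Let $B$ be the direct image of $\OO_P$ by the graph embedding. Then $F_1B\subset V_d^{|d|}B$ for all positive weights $d$.}
\msn
{\it Proof.} We use the restriction theorem for Hodge modules (\cite{CD}, \cite{CDS}) in the weighted form given in \cite{CDO}. It says in top degree that, for any $d$, the image of $F_pV_d^{|d|}B$ in
$$B\big/{\textstyle\sum}_jt_jB={\mathscr H}^r_Y(\OO_P)$$
is the $p$-th piece of the Hodge filtration. So this image is independent of $d$. The hypothesis means that $F_1B\subset V^rB$. Hence $F_1V_d^{|d|}B$ and $F_1B$ have the same image. The $t_j$ act on $\Gr^FB$ as the regular sequence $f_1,\dots,f_r$, which implies that $F_1B\cap\sum_jt_jB=\sum_jt_jF_1B$. We thus get
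$$F_1B=F_1V_d^{|d|}B+{\textstyle\sum}_jt_jF_1B.$$
The $t_j$ are nilpotent on $F_1B/F_1V_d^{|d|}B$. So this quotient vanishes, and Lemma~2.3 follows.
\msn
{\bf 2.4.~Examples.} We show that the bounds in Theorems~2 and 3 are attained, and that the restriction on $\ga$ cannot be removed from Theorem~1.
\msn
{\bf Example~2.4a.} Let $Z\subset\C^{n+r}$ be the cone over a smooth complete intersection of $r$ hypersurfaces of the same degree $a$, where $n\ges2$ and $ra<n+r\les(r+1)a$. Put $\ga:=(n+r)/a-r$. By 2.3 we have $\alt_0(Z)\ges r+\ga$. The right-hand side of (5) for this $\ga$ is $(n+r-ra)^na^r$, which is the upper bound in (iii) of 1.2. So equality holds. The proof in 2.2 then shows that the factor $1/\ga$ in Theorem~1 is optimal as well.
\msn
{\bf Example~2.4b.} For a Du Val singularity, $\alt-r$ is the inverse of the Coxeter number. So condition (a) of Theorem~3 allows the singularities $A_1,A_2$ on a cubic surface, and only $A_1$ on an intersection of two quadrics in $\PP^4$. These are exactly the singularities of the K-semistable surfaces in the two families, see \cite{OSS}.
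\sk
An ordinary double point of dimension at least $3$ is $1$-Du Bois. Hence every nodal Fano complete intersection of index $1$ or $2$ and of dimension at least $3$ in a projective space is K-semistable. The same holds for nodal linear sections of index $1$ and of dimension at least $3$ of a rational homogeneous space of Picard number $1$, since the latter is K\"ahler--Einstein. This applies for instance to the nodal threefold sections of the Mukai varieties of genus $7,8,9,10$. The number and the position of the nodes are arbitrary.
\msn
{\bf Example~2.4c.} Let $X=\C^4\times\C^4$ with vector coordinates $a,b$. Set $p:=a\wedge b$ and $f:=p_{12}+p_{34}$. Then $Z:=\{f=0\}$ is a nondegenerate quadric cone, and $\alt_0(Z)-1=3$. The subvariety $T:=\{p=0\}$ has codimension $2$ in $Z$. For a function $h$ on $Z$ with homogeneous components $h_k$, set
$$u(h):=\min\nolimits_k\,(k+{\rm ord}_Th_k).$$
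On the blow-up of the vertex, this is the order of vanishing along the intersection of the exceptional divisor with the proper transform of $T$. So $A_Z(u)=6+2=8$. The valuation is invariant under ${\rm GL}_2\times{\rm Sp}_4$. The representation $\OO(Z)$ is multiplicity-free, and its highest weight vectors span a polynomial ring in two variables. The same then holds for $\Gr_u\OO_{Z,0}$, so $u$ is special by \cite{Po}.
\sk
Suppose there is $v$ as in Theorem~1 with $v(f)=8/3$. The components of $p$ have value at least $3$ under $u$. So there is a $2$-vector $c$ with coefficients in $\OO_{X,0}$ such that the components of $p':=p-fc$ have value at least $3$ under $v$. From $p'_{12}+p'_{34}=(1-c_{12}-c_{34})f$ we see that $c(0)\ne0$. Hence some component $h$ of $a\wedge c$ has a nonzero linear part, and $v(h)\les u(h|_Z)=1$. But $f\,a\wedge c=-a\wedge p'$, which gives $v(h)\ges4-8/3>1$. So no such $v$ exists.

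\end{document}
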